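\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\eps{\varepsilon}
\def\lam{\lambda}
\def\1{\mathbf{1}}
\def\TV{\mathrm{TV}}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The Bethe free energy beyond uniqueness]{Non-existence probabilities and the Bethe free energy beyond uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

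\begin{abstract}
We show that the maximum of the Bethe free energy governs partition functions on sparse graphs and hypergraphs far beyond the uniqueness threshold of the infinite tree, with no assumption of symmetry or attractiveness. For every $p\le 1/2$ and every locally tree-like hypergraph, the probability that a $p$-random vertex set induces no edges, or at most a given number of edges, is at least the Bethe prediction up to a factor $e^{o(n)}$. The same bound holds for spin systems with arbitrary fields and interactions up to the Kesten--Stigum threshold, and this threshold is sharp.

The matching upper bound holds at all temperatures outside a superexponentially small fraction of hypergraphs. For pairwise interactions it holds on every locally tree-like graph of bounded degree, up to a constant fraction of the threshold. As an application we find the exponential growth rate of the number of independent sets in the Erd\H{o}s--R\'enyi graph and hypergraph at every constant average degree.
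\end{abstract}

\maketitle

\section{Introduction}

The Bethe free energy is a formula for the logarithm of a partition function that is exact on trees. A basic question in probabilistic combinatorics, statistical physics and inference is when it remains correct, to first order, on a graph or hypergraph that only looks like a tree locally.

There are two general answers. If the model on the infinite tree has a unique Gibbs measure, in a sufficiently robust sense, then marginals can be computed by iterating Belief Propagation (BP) and the formula follows~\cite{BG,DMS,Weitz}. If the model is attractive, or becomes so after a change of variables, then correlation inequalities can take the place of uniqueness~\cite{DM,Ruozzi,SS}. Hypergraph independent sets and frustrated spin systems are not attractive. Beyond uniqueness their free energy is not even determined by the local structure, as one sees by comparing random regular graphs with random regular bipartite graphs. The natural prediction there is the \emph{global maximum} of the Bethe free energy of the given instance.

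We introduce a method for proving this prediction. Uniqueness arguments require the influences of distant vertices to have a small sum. We require only a small sum of \emph{squares}, and only at maximizers of the Bethe free energy. BP may have many fixed points and need not converge. We begin with a concrete application and then state the general results.

\subsection{Independent sets in sparse random hypergraphs}

Fix $k\ge2$. An independent set of a $k$-uniform hypergraph $G$ is a vertex set containing no edge, and $Z_G(\lam)=\sum_I\lam^{|I|}$ is the hard-core partition function. Let $G_k(n,d)$ be the random hypergraph on $[n]$ that contains each $k$-set independently with probability $d/\binom{n-1}{k-1}$.

The cavity method predicts $\log Z_G(\lam)$ in terms of a distributional equation. Given a law $\pi$ on $[0,1/2]$, let $Y_i,Y_{ij}$ be independent samples from $\pi$, let $D$ be an independent Poisson variable of mean $d$, and put
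\[
 Q=\prod_{i=1}^{D}\Big(1-\prod_{j=1}^{k-1}Y_{ij}\Big),\qquad
 \cP(\pi)=\E\log(1+\lam Q)-\frac{d(k-1)}{k}\,\E\log(1-Y_1\cdots Y_k).
\]
Call $\pi$ a \emph{fixed point} if $\lam Q/(1+\lam Q)$ has law $\pi$. For $\lam\le1$ a fixed point exists by the Schauder--Tychonoff theorem. For graphs, formulas of this kind are known at low connectivity or high temperature (see, e.g.,~\cite{DMS,KSch}), and rapid mixing was recently proved for $\lam=O(d^{-1/2})$~\cite{Schiller}. We obtain a range of $\lam$ that does not depend on $d$.

\begin{theorem}\label{thmER}
Fix $k\ge2$, $d>0$ and $0<\lam\le1$. For every fixed point $\pi$,
\[
 \frac1n\log Z_{G_k(n,d)}(\lam)\to\cP(\pi)\qquad\text{in probability.}
\]
\end{theorem}

The case $\lam=1$ gives the number of independent sets up to a factor $e^{o(n)}$.

\subsection{Non-existence probabilities and lower tails}

Let $G=(V,E)$ be a $k$-uniform hypergraph on $n$ vertices, and let $\mathbf X$ be the number of edges induced by a $p$-random subset of $V$.

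Jenssen, Perkins, Potukuchi and Simkin~\cite{JPPS1} studied the lower tail of $\mathbf X$ for hypergraphs with small codegrees and maximum degree $\Delta\to\infty$, in the critical regime $p=c\Delta^{-1/(k-1)}$. They proved the Bethe formula for $c$ below the uniqueness threshold. The restriction on $c$ was then removed by the same authors~\cite{JPPS2} and, independently, by Kwan and Pham~\cite{KP}, who also treat lower tails. For every fixed $c$,
\begin{equation}\label{eqCritical}
 \log\P_p(\mathbf X=0)=\max_{x\in[0,1]^V}\Big\{-\sum_{v}\Big(x_v\log\frac{x_v}{p}-x_v+p\Big)-\sum_{e}\prod_{v\in e}x_v\Big\}+o(np).
\end{equation}
This formula does not apply at fixed degree, and when $p$ is far above the critical regime an error $o(np)$ can exceed $\log Z_G(\lam)$ itself. We work with bounded average degree and constant $p$.

Here the full Bethe functional is needed. Let $\Omega$ be a finite set of $q\ge 2$ spins. A \emph{pseudomarginal} $b$ consists of distributions $b_v$ on $\Omega$ for $v\in V$ and $b_e$ on $\Omega^e$ for $e\in E$, such that $b_v$ is the marginal of $b_e$ whenever $v\in e$. Write $\cL(G)$ for the set of pseudomarginals, $H$ for entropy and $d_v$ for the degree of $v$. The \emph{Bethe entropy} is
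\[
 S(b)=\sum_eH(b_e)-\sum_v(d_v-1)H(b_v)=\sum_vH(b_v)-\sum_eI(b_e),
\]
where $I(b_e)=\sum_{v\in e}H(b_v)-H(b_e)\ge0$. For $\Omega=\{0,1\}$, put $X(b)=\sum_eb_e(1,\dots,1)$ and
\begin{align*}
 \cB_p(b)&=S(b)+\sum_v\big(b_v(1)\log p+b_v(0)\log(1-p)\big),\\
 \Phi_G(p,T)&=\max\{\cB_p(b): b\in\cL(G),\ X(b)\le T\}.
\end{align*}
For $T=0$ and small marginals, the leading terms of this problem are those in~\eqref{eqCritical}.

A \emph{path} of length $R$ is a sequence $v_0,e_1,v_1,\dots,e_R,v_R$ of distinct vertices and distinct edges with $v_{i-1},v_i\in e_i$. A \emph{cycle} is defined in the same way with $v_R=v_0$ and $R\ge2$, and the \emph{girth} is the length of a shortest cycle. We write `whp' for `with probability tending to $1$'. For a deterministic sequence this means `for all large $n$'.

\begin{definition}
Let $G_n$ be a sequence of $k$-uniform hypergraphs on $[n]$, possibly random.
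\begin{enumerate}
\item It is \emph{locally tree-like} if for every $\eps>0$ there is a $\Delta$ such that, for every $g$, whp one can delete at most $\eps n$ edges of $G_n$ to obtain maximum degree at most $\Delta$ and girth greater than $g$.
\item It is \emph{diffuse} if, for some constant $D$, it has at most $Dn$ edges whp and
\[
 \P(G_n=G)\le n^{-(k-1)|E(G)|+o(n)}
\]
uniformly over hypergraphs $G$ with at most $Dn$ edges.
\end{enumerate}
\end{definition}

There are $n^{(k-1)m}e^{O(n)}$ hypergraphs with $m\le Dn$ edges, so a diffuse model may be biased by a factor as large as $e^{o(n\log n)}$. Sparse Erd\H{o}s--R\'enyi, regular and regular multipartite hypergraphs are diffuse and locally tree-like. So are sparse stochastic block models with a bounded number of blocks, and random lifts of a fixed hypergraph.

\begin{theorem}\label{thmTail}
Fix $k\ge2$ and $0<p\le1/2$, and let $G_n$ be locally tree-like. Then whp, uniformly in $T\ge0$,
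\begin{equation}\label{eqTailLB}
 \log\P_p(\mathbf X\le T)\ge\Phi_{G_n}(p,T)-o(n).
\end{equation}
Moreover, $\log\P_p(\mathbf X\le T)=\Phi_{G_n}(p,T)+o(n)$ in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G_n$ is diffuse;
\item $k=2$, the degrees of $G_n$ are at most a constant $\Delta$, and $p\le1/(4\sqrt\Delta)$.
\end{enumerate}
\end{theorem}

The uniqueness threshold has order $\Delta^{-1/(k-1)}$, whereas the range $p\le1/2$ depends on neither the degree nor the uniformity. Some restriction on $p$ is necessary. For a cubic graph, taking each $b_e$ uniform on $\{01,10\}$ gives $\Phi_G(p,0)\ge\frac n2\log(p(1-p))-n$. Random cubic graphs have independence ratio bounded away from $1/2$~\cite{Bollobas}, so~\eqref{eqTailLB} fails for them when $p$ is close to $1$.

\subsection{Spin systems and the Kesten--Stigum threshold}

A \emph{spin system} on $G$ consists of fields $h_v:\Omega\to\R$ and interactions $J_e:\Omega^e\to\R$. Its partition function and maximum Bethe free energy are
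\[
 Z=\sum_{\sigma\in\Omega^V}\exp\Big(\sum_vh_v(\sigma_v)+\sum_eJ_e(\sigma_e)\Big),\quad
 \Phi=\max_{b\in\cL(G)}\Big\{S(b)+\sum_v\langle h_v,b_v\rangle+\sum_e\langle J_e,b_e\rangle\Big\}.
\]
The system has \emph{strength at most $\beta$} if $|J_e|\le\beta$ for every $e$. The fields are unrestricted.

We say that $G_n$ has \emph{growth at most $\Lambda$} if there is a $C$ such that, for every fixed $R\ge1$, whp $G_n$ has at most $C\Lambda^Rn$ paths of length $R$. Maximum degree $\Delta\ge2$ gives growth at most $(k-1)(\Delta-1)$, and $G_k(n,d)$ has growth at most $(k-1)d$. The usual uniqueness condition is $\Lambda\tanh\beta<1$. The Kesten--Stigum threshold~\cite{KS} is $\Lambda\tanh^2\beta=1$.

\begin{theorem}\label{thmSpin}
Fix $k,q\ge2$ and $\beta>0$. Let $G_n$ be locally tree-like with growth at most $\Lambda$, and suppose that
\begin{equation}\label{eqKS}
 \Lambda\tanh^2\beta\le1.
\end{equation}
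Then whp, uniformly over all spin systems on $G_n$ of strength at most $\beta$,
\begin{equation}\label{eqSpinLB}
 \log Z\ge\Phi-o(n).
\end{equation}
Moreover, $\log Z=\Phi+o(n)$ in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G_n$ is diffuse;
\item $k=2$, the degrees of $G_n$ are at most a constant $\Delta$, and $\beta\le1/(2q\sqrt\Delta)$.
\end{enumerate}
\end{theorem}

The fields and interactions may be chosen by an adversary who sees $G_n$.

Condition~\eqref{eqKS} is sharp, both for~\eqref{eqSpinLB} and for (a). Consider the Ising antiferromagnet $J_{uv}=-\beta\sigma_u\sigma_v$ with no field on the random $\Delta$-regular graph, $\Delta\ge3$. Uniform vertex marginals give $\Phi\ge n(\log2+\frac\Delta2\log\cosh\beta)$. Coja-Oghlan, Loick, Mezei and Sorkin~\cite[Theorem~1.1]{CLMS} proved that $\lim\frac1n\E\log Z$ is strictly less than $\log2+\frac\Delta2\log\cosh\beta$ whenever $(\Delta-1)\tanh^2\beta>1$, and $\log Z$ is concentrated. Thus \emph{on the random regular graph, the Bethe formula holds for all spin systems of strength at most $\beta$ if and only if $(\Delta-1)\tanh^2\beta\le1$.}

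Earlier results beyond uniqueness for non-attractive models mostly concern particular random instances. The zero-field antiferromagnet on the random regular graph is treated up to the Kesten--Stigum threshold in~\cite{CLMS}; see~\cite{BHLLR} for zero-freeness. Bethe-type formulas for random factor graphs are derived in~\cite{BCO,CP1,CP2} under hypotheses such as replica symmetry or convexity.

\subsection{An upper bound at all temperatures}

The upper bounds in both parts (a) come from one statement, which has no restriction on the weights. For a distribution $\nu$ on $\Omega^V$, let $b(\nu)\in\cL(G)$ be its family of vertex and edge marginals.

\begin{theorem}\label{thmUpper}
For all $k,q\ge2$ and $D,\eps>0$ there is a $\delta>0$ such that the following holds for large $n$ and all $m\le Dn$. All but at most $n^{(k-1)m-\delta n}$ of the $k$-uniform hypergraphs on $V=[n]$ with $m$ edges have this property: for every non-zero $W:\Omega^V\to[0,\infty)$ there is a distribution $\nu$ supported on $\{W>0\}$ with
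\[
 \log\sum_\sigma W(\sigma)\le S(b(\nu))+\E_\nu\log W+\eps n.
\]
In particular, on each such hypergraph $G$ we have $\log Z\le\Phi+\eps n$ for every system with $q$ spins and, when $q=2$, $\log\P_p(\mathbf X\le T)\le\Phi_G(p,T)+\eps n$ for all $p\in(0,1)$ and $T\ge0$.
\end{theorem}

We note two limits of these results. For an arbitrary locally tree-like sequence we prove the upper bound only in the ranges (b). Also, the hypergraphs that encode subgraphs or arithmetic progressions have growing degrees and many short cycles, so our theorems do not contain~\eqref{eqCritical}.

\subsection{Methods}

The partition function is the sum of the partition functions obtained by clamping a vertex $v$ to each of its spins. For the lower bound we show that the Bethe partition function $e^\Phi$ is almost at most the corresponding sum, and then clamp the vertices one at a time. Weller and Jebara~\cite{WJ} proved an exact inequality of this form for attractive binary models. It fails for frustrated models, and our main lemma controls the failure.

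Given a maximizer $b$, we condition it on the spin of $v$ inside a ball of radius $R$ and leave it unchanged outside. The mismatch along the boundary has mean zero, so its first-order cost cancels. What remains is a sum of squared correlations, and this is how the Kesten--Stigum condition arises. We pass to a new global maximizer after every step, so we never need to follow a branch of BP fixed points. This distinguishes the argument from the greedy process guided by a single fixed point in~\cite{JPPS2}.

Both upper bounds begin with the pinning lemma~\cite{CKPZ,Montanari,RT}, which makes most pairs of spins nearly independent. For Theorem~\ref{thmUpper} we then apply the first moment method to about $\log n$ independent samples at once. This gains enough to pay for a union bound over all possible marginals. The argument is an inhomogeneous relative of the entropy inequalities for random regular graphs in~\cite{BS,Bowen}.

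For parts (b) we reverse the clamping inequality, using the fact that the Bethe free energy is concave apart from $o(n)$ directions. Treating a few outlying eigenvectors separately is familiar from correlation rounding and sampling~\cite{BRS,JKR,KLR}. The scale $\Delta^{-1/2}$ also appears in the spectral condition for rapid mixing in~\cite{CCCYZ}.

\subsection{Outline}

Section~\ref{secPrelim} collects facts about couplings and pinnings. Section~\ref{secClamp} proves the clamping lemma, and Section~\ref{secLower} deduces the lower bounds in Theorems~\ref{thmTail} and~\ref{thmSpin}. Theorem~\ref{thmUpper} and parts (a) are proved in Section~\ref{secGeneric}, parts (b) in Section~\ref{secAll}, and Theorem~\ref{thmER} in Section~\ref{secER}.

\section{Preliminaries: couplings and pinnings}\label{secPrelim}

We use the Gibbs variational principle throughout. For non-negative weights $W$ and any distribution $\nu$, it states that $\log\sum W\ge H(\nu)+\E_\nu\log W$, with equality when $\nu\propto W$. We also use the bounds $\frac12\|\mu-\nu\|_1^2\le D(\mu\|\nu)\le\sum(\mu-\nu)^2/\nu$ on relative entropy.

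\begin{lemma}\label{lemCoupling}
Let $J:\Omega^e\to\R$, and let $b_e$ maximize $H(b_e)+\langle J,b_e\rangle$ among the couplings of given distributions $(b_u)_{u\in e}$. Then
\[
 b_e(\sigma)=e^{J(\sigma)}\prod_{u\in e}\alpha_u(\sigma_u),
\]
where $\alpha_u\ge0$ has the same support as $b_u$. If $|J|\le\beta$, then for each $u\in e$ there is a distribution $\pi$ on $\Omega^{e\setminus u}$ such that, for $s,s'$ in the support of $b_u$,
\[
 e^{-2\beta}\pi\le b_e(\cdot\mid\sigma_u=s)\le e^{2\beta}\pi,\qquad
 \|b_e(\cdot\mid\sigma_u=s)-b_e(\cdot\mid\sigma_u=s')\|_{\TV}\le\tanh\beta.
\]
\end{lemma}

\begin{proof}
If $b_e$ vanished somewhere on the product of the supports, then moving towards the product coupling would increase the entropy with infinite slope. So $b_e$ is positive there, and Lagrange multipliers give the stated form. The first bound holds with $\pi\propto\prod_{w\ne u}\alpha_w$.

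The likelihood ratio of the two conditional laws has mean $1$ and lies in an interval $[l,lM]$ with $M=e^{4\beta}$. By convexity, their distance is at most
\[
 \frac{(lM-1)(1-l)}{l(M-1)}\le\frac{\sqrt M-1}{\sqrt M+1}=\tanh\beta.\qedhere
\]
\end{proof}

A \emph{pinning} $\tau$ is an assignment of spins to a subset of $V$. For a distribution $\nu$ on $\Omega^V$, let $\nu_{uv}$ be the law of $(\sigma_u,\sigma_v)$, and put
\[
 \dep(\nu)=\Big(\frac1{n^2}\sum_{u,v\in V}\|\nu_{uv}-\nu_u\otimes\nu_v\|_{\TV}^2\Big)^{1/2}.
\]
We need the following form of the pinning lemma.

\begin{lemma}\label{lemPin}
Let $W:\Omega^V\to[0,\infty)$ be non-zero, let $\mu\propto W$, and let $L\ge1$ be an integer. There is a pinning $\tau$ such that $\nu=\mu(\cdot\mid\tau)$ satisfies $\dep(\nu)^2\le(\log q)/L$ and
\[
 \log\sum_\sigma W(\sigma)\le H(\nu)+\E_\nu\log W+L\log q+\log4.
\]
\end{lemma}

\begin{proof}
For any vertices $v,u_1,\dots,u_L$, the chain rule for mutual information under $\mu$ gives $\sum_{j\le L}I(\sigma_v;\sigma_{u_j}\mid\sigma_{u_1},\dots,\sigma_{u_{j-1}})\le\log q$. Averaging over independent uniform choices of these vertices, we find a set $U$ with $|U|<L$ and
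\[
 \frac1{n^2}\sum_{u,v}I(\sigma_u;\sigma_v\mid\sigma_U)\le\frac{\log q}{L}.
\]
Draw $\tau=\sigma_U$ from $\mu$. By the inequalities of Pinsker and Markov, the bound on $\dep(\nu)$ holds with probability at least $1/2$. Also $\mu(\tau)\ge q^{-L}/4$ with probability at least $3/4$. Choose $\tau$ with both properties, and use the identity $H(\nu)+\E_\nu\log W=\log\mu(\tau)+\log\sum W$.
\end{proof}

\section{Clamping a vertex}\label{secClamp}

In this section $R\ge1$, and $G$ has maximum degree at most $\Delta$ and girth greater than $2R+2$. Fix a vertex $v$ and let $V_j=V_j(v)$ be the set of vertices at distance $j$ from $v$. The edges that meet $V_0\cup\dots\cup V_R$ form a hypertree. Each has a unique vertex closest to $v$, which we call its \emph{top}. Such an edge is a \emph{boundary edge} if its top lies in $V_R$, and an \emph{inner edge} otherwise.

A pseudomarginal $b$ defines a Markov measure $\mu$ on the spins within distance $R$ of $v$. First draw $\sigma_v$ from $b_v$. Then, working outwards, draw the spins of each inner edge $e$ from $b_e$ conditioned on the spin of its top. The marginals of $\mu$ on vertices and inner edges are given by $b$. For $a$ and $s$ in the supports of $b_v$ and $b_u$, put
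\[
 f_u(a,s)=\frac{\mu(\sigma_v=a,\ \sigma_u=s)}{b_v(a)\,b_u(s)}-1.
\]
The spins along a shortest path $v=u_0,u_1,\dots,u_R$ form a Markov chain, so
\begin{equation}\label{eqChain}
 f_{u_{j+1}}(a,s)=\E_\mu\big[f_{u_j}(a,\sigma_{u_j})\mid\sigma_{u_{j+1}}=s\big],\qquad \E_\mu f_{u_j}(a,\sigma_{u_j})=0.
\end{equation}

\begin{definition}\label{defDecor}
The pseudomarginal $b$ is \emph{$(\gamma,R,\eta)$-decorrelated at $v$} if:
\begin{enumerate}[label=\textup{(\roman*)}]
\item for each edge $e$ and each $u\in e$ there is a distribution $\pi_{e,u}$ on $\Omega^{e\setminus u}$ with $b_e\ge\gamma\,b_u\otimes\pi_{e,u}$;
\item $|f_u|\le\gamma$ for all $u\in V_R$;
\item $\sum_{u\in V_R}\E_{b_v\otimes b_u}f_u^2\le\eta$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lemClamp}
Suppose $b$ is $(\gamma,R,\eta)$-decorrelated at $v$. Then there are $b^a\in\cL(G)$, for $a$ in the support of $b_v$, such that $b=\sum_ab_v(a)b^a$, the distribution $b^a_v$ is the point mass at $a$, and
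\[
 H(b_v)+\sum_ab_v(a)S(b^a)\ge S(b)-\frac{\Delta\eta}{\gamma}.
\]
Moreover, $b^a_e=b_e$ unless $e$ is an inner or boundary edge.
\end{lemma}

\begin{proof}
On inner edges, and on vertices within distance $R$ of $v$, let $b^a$ be given by the marginals of $\mu(\cdot\mid\sigma_v=a)$. On a boundary edge $e$ with top $u$, put
\[
 b^a_e=b_e+(b^a_u-b_u)\otimes\pi_{e,u}.
\]
Everywhere else put $b^a=b$. Since $b^a_u-b_u=f_u(a,\cdot)\,b_u$, conditions (i) and (ii) show that $b^a_e\ge0$. Its marginal at $u$ is $b_u^a$, and its marginal at any other $w\in e$ is $b_w$. Thus $b^a\in\cL(G)$, and by construction the $b^a$ average to $b$.

For a vertex or edge $x$, let
\[
 g_x=H(b_x)-\sum_ab_v(a)H(b_x^a)=\sum_ab_v(a)D(b^a_x\|b_x).
\]
The vertex $v$ is the top of $d_v$ edges, and every other vertex $u$ within distance $R$ is the top of $d_u-1$ edges. Therefore
\[
 S(b)-\sum_ab_v(a)S(b^a)=\sum_eg_e-\sum_u(d_u-1)g_u=g_v+\sum_{e\text{ inner or boundary}}\big(g_e-g_{\mathrm{top}(e)}\big).
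\]
We have $g_v=H(b_v)$. For an inner edge $e$ with top $u$, the Markov property gives $g_e=I(\sigma_v;\sigma_e)=I(\sigma_v;\sigma_u)=g_u$. For a boundary edge $e$ with top $u$,
\[
 g_e-g_u\le g_e\le\sum_ab_v(a)\sum_{s,x}\frac{f_u(a,s)^2\,b_u(s)^2\,\pi_{e,u}(x)^2}{b_e(s,x)}\le\frac1\gamma\,\E_{b_v\otimes b_u}f_u^2 .
\]
Each $u\in V_R$ is the top of at most $\Delta$ edges, so (iii) completes the proof.
\end{proof}

For a pinning $\tau$, let $\cL^\tau$ be the set of $b\in\cL(G)$ for which $b_u$ is the point mass at $\tau_u$ for every pinned $u$. It is compact and non-empty. We identify a configuration $\sigma$ with the unique element of $\cL^\sigma$, which has Bethe entropy $0$.

\begin{lemma}\label{lemIterate}
Let $\cE:\cL(G)\to\R$ be continuous. Suppose that, for every pinning $\tau$ and vertex $v$, every maximizer $b$ of $S+\cE$ on $\cL^\tau$ is $(\gamma,R,\eta_v)$-decorrelated at $v$. Suppose also that its decomposition in Lemma~\ref{lemClamp} satisfies $\sum_ab_v(a)\cE(b^a)\ge\cE(b)-\xi$. Then
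\[
 \log\sum_\sigma e^{\cE(\sigma)}\ge\max_{\cL(G)}(S+\cE)-\frac\Delta\gamma\sum_v\eta_v-\xi n.
\]
\end{lemma}

\begin{proof}
Let $\Phi^\tau$ be the maximum of $S+\cE$ on $\cL^\tau$, attained at $b$, and let $v$ be unpinned. Write $(\tau,a)$ for the extension of $\tau$ that gives $v$ the spin $a$. A point mass has no non-trivial convex decomposition, so $b^a\in\cL^{(\tau,a)}$. By the Gibbs variational principle and Lemma~\ref{lemClamp},
\[
 \log\sum_{a\in\Omega}e^{\Phi^{(\tau,a)}}\ge H(b_v)+\sum_ab_v(a)\,(S+\cE)(b^a)\ge\Phi^\tau-\frac{\Delta\eta_v}{\gamma}-\xi.
\]
Apply this to the vertices in any fixed order, starting from the empty pinning.
\end{proof}

\section{Correlations at a maximizer and the lower bounds}\label{secLower}

\subsection{Spin systems}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thmSpin}]
Put $\theta=\tanh\beta$. A locally tree-like sequence has $O(n)$ edges whp, so multiplying every $J_e$ by $1-\eps$ changes $\log Z$ and $\Phi$ by $O(\eps n)$. We may therefore assume that $\Lambda\theta^2<1$.

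Deleting an edge has the same effect on $Z$ and $\Phi$ as setting $J_e=0$, because $I(b_e)$ vanishes for the product coupling. It therefore changes $\log Z$ and $\Phi$ by at most $\beta$. So it suffices to prove the bound for a fixed maximum degree $\Delta$ and girth greater than $2R+2$, with an error per vertex that tends to $0$ as $R\to\infty$.

Take $\cE(b)=\sum_v\langle h_v,b_v\rangle+\sum_e\langle J_e,b_e\rangle$, which is linear, so that $\xi=0$. Let $b$ maximize $S+\cE$ on some $\cL^\tau$. Each $b_e$ is an optimal coupling of its marginals, so Lemma~\ref{lemCoupling} applies. It gives (i) with $\gamma=e^{-2\beta}$, and it gives $0\le f_{u_1}+1\le e^{4\beta}$. It also shows that each step of~\eqref{eqChain} multiplies the oscillation of $f_{u_j}(a,\cdot)$ by at most $\theta$. As these functions have mean zero,
\[
 |f_u|\le e^{4\beta}\theta^{R-1}\qquad(u\in V_R).
\]
Hence (ii) holds for large $R$, and (iii) holds with $\eta_v=e^{8\beta}\theta^{2R-2}|V_R(v)|$. The growth condition gives $\sum_v|V_R(v)|\le C\Lambda^Rn$. By Lemma~\ref{lemIterate},
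\[
 \log Z\ge\Phi-C\Delta e^{10\beta}\theta^{-2}(\Lambda\theta^2)^R\,n.\qedhere
\]
\end{proof}

\subsection{Lower tails}

Now let $\Omega=\{0,1\}$. A single correlation need not be small here. However, a vertex with many influential edges is itself unlikely to be occupied, and this gives a bound that does not involve the degree. Call a vertex $u$ \emph{free} if $0<b_u(1)<1$.

\begin{lemma}\label{lemHardCore}
Let $R\ge k+1$, let $G$ have girth greater than $2R+2$, and let $b\in\cL(G)$. Let $\zeta\in[0,1]$, and let $p_{u\to e}\in[0,1]$ for $u\in e\in E$, with $p_{u\to e}=b_u(1)$ whenever $u$ is not free. Put $t_{e\to u}=\zeta\prod_{w\in e\setminus u}p_{w\to e}$, and suppose that
\begin{align}
 b_e(\sigma)&\propto\Big(1-\zeta\prod_{u\in e}\sigma_u\Big)\prod_{u\in e}p_{u\to e}^{\sigma_u}(1-p_{u\to e})^{1-\sigma_u}&&\text{for all }e,\label{eqBP1}\\
 \frac{p_{u\to e}}{1-p_{u\to e}}&\le\prod_{e'\ni u,\ e'\ne e}(1-t_{e'\to u})&&\text{for all free }u\text{ and }e\ni u.\label{eqBP2}
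\end{align}
Then $b$ is $(2^{1-k},R,2^{-R})$-decorrelated at every vertex.
\end{lemma}

\begin{proof}
By~\eqref{eqBP2}, $p_{u\to e}\le1/2$ for free $u$. For (i), let $\pi_{e,u}$ be the point mass that gives spin $0$ to the free vertices of $e\setminus u$ and gives the other vertices their fixed spins. By~\eqref{eqBP1}, this configuration has conditional probability at least $2^{1-k}$ given $\sigma_u$.

If the path from $v$ to $u\in V_R$ contains a vertex that is not free, then $f_u=0$. So consider two free vertices $u,w$ of an edge $e$. Write $p_u,p_w$ for their messages to $e$, and $z=\zeta\prod_{y\in e\setminus\{u,w\}}p_{y\to e}$. Their joint law is a product of Bernoulli laws reweighted by $1-z\sigma_u\sigma_w$. The two spins are thus negatively correlated, and each equals $1$ with conditional probability at most $1/2$ given the other. It follows that $0\le f_{u_1}+1\le2$, and that each step of~\eqref{eqChain} at least halves the oscillation. Hence $|f_u|\le2^{2-R}\le2^{1-k}$ on $V_R$, which is (ii).

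For (iii), the correlation coefficient $\rho_{uw}$ of the two spins satisfies
\[
 \rho_{uw}^2=\frac{z^2p_up_w(1-p_u)(1-p_w)}{(1-zp_u)(1-zp_w)}\le z^2p_up_w=z\,p_{u\to e}\,t_{e\to u}.
\]
If $e\setminus u$ has $j\ge1$ free vertices, then $z\le2^{1-j}\le1/j$ and $t_{e\to u}\le1/2$. Let $E_u$ be the set of edges at $u$ that contain another free vertex. Summing over the free neighbors $w$ of $u$ and using~\eqref{eqBP2}, we get
\[
 \sum_w\rho_{uw}^2\le\sum_{e\in E_u}t_{e\to u}\prod_{e'\in E_u\setminus\{e\}}(1-t_{e'\to u})\le\frac12\Big(1-\prod_{e\in E_u}(1-2t_{e\to u})\Big)\le\frac12.
\]
The middle inequality compares the probability that exactly one of a family of independent events occurs with the probability that an odd number of them occur.

For binary variables, $\E_{b_v\otimes b_u}f_u^2$ is the squared correlation of $\sigma_v$ and $\sigma_u$. Correlations multiply along a two-state Markov chain. Summing over paths one step at a time gives (iii) with $\eta=2^{-R}$.
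\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thmTail}]
Deleting a set $F$ of edges cannot decrease $\Phi_G(p,T)$. It increases $\P_p(\mathbf X\le T)$ by a factor of at most $(1-p)^{-|F|}$, by Harris's inequality applied to the event that a chosen vertex of each edge of $F$ is absent. So we may again assume a fixed maximum degree $\Delta$ and girth greater than $2R+2$, with $R\ge k+1$ large.

We replace the constraint by a smooth penalty and take
\[
 \cE(b)=\sum_v\big(b_v(1)\log p+b_v(0)\log(1-p)\big)-n^{-1/2}(X(b)-T)_+^2 .
\]
In Lemma~\ref{lemClamp}, the values $X(b^a)$ average to $X(b)$ and differ from it by $O(1)$. Hence we may take $\xi=O(n^{-1/2})$, with an implied constant depending on $k,\Delta,R$.

Let $b$ maximize $S+\cE$ on some $\cL^\tau$. Hold fixed all vertices that are not free, which include the pinned ones. As in Lemma~\ref{lemCoupling}, each $b_e$ is positive on all configurations consistent with the fixed spins, so we may use Lagrange multipliers for the remaining variables. Put $\lam=p/(1-p)\le1$, and define $\zeta\in[0,1)$ by $-\log(1-\zeta)=2n^{-1/2}(X(b)-T)_+$. For free $u$, write the multiplier of the constraint $b_e(\sigma_u=1)=b_u(1)$ as $\log r_{u\to e}$, and let $o_u=b_u(1)/b_u(0)$.

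Stationarity in $b_e$ gives~\eqref{eqBP1} with $p_{u\to e}/(1-p_{u\to e})=r_{u\to e}$. Stationarity in $b_u$ and the constraint itself give
\[
 \lam\,o_u^{d_u-1}=\prod_{e\ni u}r_{u\to e},\qquad o_u=r_{u\to e}(1-t_{e\to u}).
\]
Together these yield $r_{u\to e}=\lam\prod_{e'\ni u,\,e'\ne e}(1-t_{e'\to u})$, which implies~\eqref{eqBP2}. Lemmas~\ref{lemHardCore} and~\ref{lemIterate} now give
\begin{equation}\label{eqPenalty}
 \log\E_p\exp\big(-n^{-1/2}(\mathbf X-T)_+^2\big)\ge\Phi_G(p,T)-2^{k-1-R}\Delta n-O(\sqrt n).
\end{equation}

The expectation is at most $\P_p(\mathbf X\le T+n^{4/5})+e^{-n^{11/10}}$. A set that induces at most $T+n^{4/5}$ edges can be made to induce at most $T$ by removing at most $n^{4/5}+1$ vertices. This map is at most $e^{o(n)}$-to-one, and it does not decrease the probability of a set because $p\le1/2$. Since $\P_p(\mathbf X\le T)\ge2^{-n}$, the left side of~\eqref{eqPenalty} is at most $\log\P_p(\mathbf X\le T)+o(n)$. Letting $R\to\infty$ completes the proof.
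\end{proof}

\section{The upper bound for almost all hypergraphs}\label{secGeneric}

We show that, on almost every hypergraph, the Bethe entropy bounds the entropy of every distribution whose pairs of spins are mostly nearly independent.

\begin{lemma}\label{lemEntropy}
For all $k,q\ge2$ and $D,\eps>0$ there is a $\delta>0$ such that, for large $n$ and $m\le Dn$, all but at most $n^{(k-1)m-\delta n}$ of the $k$-uniform hypergraphs on $[n]$ with $m$ edges satisfy
\[
 H(\nu)\le S(b(\nu))+\eps n\qquad\text{for every $\nu$ with }\dep(\nu)\le n^{-1/5}.
\]
\end{lemma}

\begin{proof}
Let $\eta=\eps/(3+(k+1)D)$. Choose finite sets $\cN_1$ and $\cN_k$ of strictly positive distributions on $\Omega$ and $\Omega^k$, such that every distribution is pointwise at most $e^\eta$ times a member of the corresponding set. They exist by compactness, after mixing with a little of the uniform distribution. Let $\rho$ be the smallest entry of a member of $\cN_1$. Put $r=\lfloor c\log n\rfloor$ with $c=1/(20\log(1/\rho))$, so that $\rho^{-2r}\le n^{1/10}$.

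A \emph{labeling} assigns some $\pi_v\in\cN_1$ to each $v\in[n]$ and some $\psi_j\in\cN_k$ to each $j\in[m]$. There are $e^{O(n)}$ labelings. Given a labeling and a sequence $e_1,\dots,e_m\in[n]^k$, define
\[
 w(\sigma)=\prod_v\pi_v(\sigma_v)\prod_{j=1}^m\frac{\psi_j(\sigma_{e_j})}{\prod_{i=1}^k\pi_{e_j(i)}(\sigma_{e_j(i)})}.
\]
For an $r$-tuple $\bar\sigma=(\sigma^1,\dots,\sigma^r)$ of configurations and $s\in\Omega^r$, put
\[
 A_s(\bar\sigma)=\frac1n\sum_v\frac{\1\{(\sigma_v^1,\dots,\sigma_v^r)=s\}}{\pi_v^{\otimes r}(s)}.
\]
Call $\bar\sigma$ \emph{balanced} if $A_s(\bar\sigma)\le2e^{\eta r}$ for every $s$. This notion does not involve the edges. Let
\[
 K=\sum_{\bar\sigma\text{ balanced}}w(\sigma^1)\cdots w(\sigma^r).
\]

\emph{An upper bound on $K$.} Choose the $e_j$ independently and uniformly from $[n]^k$. For balanced $\bar\sigma$, the factor of $w(\sigma^1)\cdots w(\sigma^r)$ belonging to $e_j$ has expectation
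\[
 \sum_{s_1,\dots,s_k\in\Omega^r}\psi_j^{\otimes r}(s_1,\dots,s_k)\prod_{i=1}^kA_{s_i}(\bar\sigma)\le(2e^{\eta r})^k.
\]
The vertex factors sum to at most $1$, so $\E K\le(2e^{\eta r})^{km}$. Put $\delta=\eta c/3$. By Markov's inequality and a union bound, outside an event of probability $e^{O(n)-\eta rn}\le n^{-2\delta n}$, every labeling satisfies
\begin{equation}\label{eqKupper}
 \log K\le km(\eta r+\log2)+\eta rn.
\end{equation}
Each hypergraph arises from at least $m!\ge n^me^{-n}$ sequences. Hence all but at most $n^{(k-1)m-\delta n}$ hypergraphs arise from a sequence for which~\eqref{eqKupper} holds for every labeling. Fix such a hypergraph and sequence.

\emph{A lower bound on $K$.} Let $\dep(\nu)\le n^{-1/5}$, and choose a labeling with $\nu_v\le e^\eta\pi_v$ and $\nu_{e_j}\le e^\eta\psi_j$. Use these bounds for the numerators of $w$, and use $-\E_\nu\log\pi_v(\sigma_v)\ge H(\nu_v)$ for the denominators. This gives
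\begin{equation}\label{eqLogw}
 \E_\nu\log w\ge-S(b(\nu))-\eta(n+m).
\end{equation}
Under $\nu^{\otimes r}$ we have $\E A_s\le e^{\eta r}$ and
\[
 \sum_s\var A_s\le\frac{\rho^{-2r}}{n^2}\sum_{u,v}\big\|\nu_{uv}^{\otimes r}-(\nu_u\otimes\nu_v)^{\otimes r}\big\|_1\le2r\rho^{-2r}\dep(\nu)=o(1).
\]
By Chebyshev's inequality, $\bar\sigma$ is balanced with probability $1-o(1)$. Conditioning $\nu^{\otimes r}$ on this event changes its entropy by $o(rn)$. It also changes the mean of $\sum_i\log w(\sigma^i)$ by $o(rn)$, since $|\log w|=O(n)$. The Gibbs variational principle therefore gives
\[
 \log K\ge r\big(H(\nu)+\E_\nu\log w\big)-o(rn).
\]
Combining this with~\eqref{eqKupper} and~\eqref{eqLogw}, and dividing by $r$, we obtain
\[
 H(\nu)-S(b(\nu))\le\eta\big(2n+(k+1)m\big)+o(n)\le\eps n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmUpper} and of part \textup{(a)} of Theorems~\ref{thmTail} and~\ref{thmSpin}]
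Apply Lemma~\ref{lemPin} with $L=\lceil\sqrt n\rceil$, and then Lemma~\ref{lemEntropy} with $\eps/2$. This proves the first assertion of Theorem~\ref{thmUpper}. For the weights of a spin system, $S(b(\nu))+\E_\nu\log W\le\Phi$. For lower tails, take $W(\sigma)=\P_p(\sigma)\1\{X(\sigma)\le T\}$. Then $X(b(\nu))\le T$, and $S(b(\nu))+\E_\nu\log W=\cB_p(b(\nu))\le\Phi_G(p,T)$.

For each fixed $\eps$, a diffuse $G_n$ is exceptional or has more than $Dn$ edges with probability at most $(Dn+1)n^{-\delta n+o(n)}+o(1)=o(1)$. Together with Section~\ref{secLower}, this proves both parts (a).
\end{proof}

\section{The upper bound for all locally tree-like graphs}\label{secAll}

In this section $k=2$ and the maximum degree is at most $\Delta$. We treat two cases together.
\begin{itemize}
\item \emph{Spin systems.} Here $|J_e|\le\beta\le1/(2q\sqrt\Delta)$, and $W$ is the weight in the definition of $Z$.
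\item \emph{Lower tails.} Here $p\le1/(4\sqrt\Delta)$ and $W(\sigma)=\P_p(\sigma)\1\{X(\sigma)\le T\}$. We put $h_v(1)=\log p$, $h_v(0)=\log(1-p)$ and $J_e(s,t)=-yst$, where $y\ge0$ is a parameter. All estimates will be uniform in $y$ and $T$.
\end{itemize}

We may assume that the girth tends to infinity. Indeed, this can be arranged by deleting all edges at a set of $o(n)$ vertices. For spin systems the deletion changes $\log Z$ and $\Phi$ by $o(n)$. For lower tails it cannot decrease the probability, and it increases $\Phi_G(p,T)$ by $o(n)$, since in the original graph we may give those vertices spin $0$.

For vertex distributions $x=(x_u)_{u\in V}$ and an edge $e=uw$, let $F_e(x)$ be the maximum of $\langle J_e,b_e\rangle-I(b_e)$ over couplings $b_e$ of $x_u$ and $x_w$. Then
\[
 B(x)=\sum_u\big(H(x_u)+\langle h_u,x_u\rangle\big)+\sum_eF_e(x)
\]
is the largest Bethe free energy of a pseudomarginal with vertex marginals $x$.

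\subsection{Concavity outside a small subspace}

Let $M$ be the symmetric matrix on $(\R^\Omega)^V$ with a block $M_{uw}$ for each edge and zeros elsewhere. For spin systems take $M_{uw}=J_{uw}$ and $\rho=1$. For lower tails take $M_{uw}(s,t)=-st$ and $\rho=2\sqrt\Delta$. In both cases the operator norms of the blocks satisfy $2\sqrt\Delta\,\|M_{uw}\|\le\rho$.

If the girth exceeds $2\ell$, then at most $(4\Delta)^\ell$ closed walks of length $2\ell$ start at any vertex, so $\tr M^{2\ell}\le qn\rho^{2\ell}$. Let $\Pi$ be the orthogonal projection onto the eigenvectors of $M$ with eigenvalue greater than $1.1\rho$. Since $\ell$ may be taken arbitrarily large,
\begin{equation}\label{eqRank}
 \rank\Pi=o(n).
\end{equation}

Let $\mu\propto W$, condition it on any pinning of positive probability, and let $x$ be the resulting vertex marginals. Fix a vertex $v$, draw $a$ from $x_v$, and let $x^a$ be the marginals after conditioning further on $\sigma_v=a$. In the next two lemmas $\E$ is the expectation over $a$. Put
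\[
 \delta=x^a-x,\qquad g_u=H(x_u)-\E H(x^a_u),\qquad D_e=\E F_e(x^a)-F_e(x).
\]
Then $\E\delta=0$, $g_v=H(x_v)$, and
\begin{equation}\label{eqGap}
 B(x)-\E B(x^a)=\sum_ug_u-\sum_eD_e.
\end{equation}
For $U\subseteq V$, let $\delta^U$ agree with $\delta$ on $U$ and vanish elsewhere. Below, $C$ denotes constants that depend only on $q$ and $\Delta$.

\begin{lemma}\label{lemConcave}
For every edge $e=uw$ we have $D_e\le\min(g_u,g_w)$. For every $U\subseteq V\setminus\{v\}$,
\begin{equation}\label{eqConcave}
 \sum_{e\subseteq U}D_e\le0.95\sum_{u\in U}g_u+C\,\E\|\Pi\delta^U\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
The function $F_e(x)+H(x_w)$ is the maximum over couplings of $\langle J_e,b_e\rangle+H(\sigma_w\mid\sigma_u)$. Conditional entropy is concave in the joint law, so this function is concave in $x$. Hence $D_e\le g_w$, and likewise $D_e\le g_u$.

Write the optimal coupling at $x$ as $\phi\cdot(x_u\otimes x_w)$. By Lemma~\ref{lemCoupling}, on the supports we have $J_e(s,t)=\log\phi(s,t)+\alpha(s)+\alpha'(t)$ for some functions $\alpha,\alpha'$. Thus $F_e(x)=\langle\alpha,x_u\rangle+\langle\alpha',x_w\rangle$, while the Gibbs variational principle gives
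\[
 F_e(x^a)\le\langle\alpha,x^a_u\rangle+\langle\alpha',x^a_w\rangle+\log\langle x_u^a,\phi\,x_w^a\rangle.
\]
The marginal constraints on $\phi$ imply $\langle x_u^a,\phi x_w^a\rangle=1+\langle\delta_u,\phi\delta_w\rangle$. Therefore
\begin{equation}\label{eqDe}
 D_e\le\E\langle\delta_u,\phi\,\delta_w\rangle.
\end{equation}

\emph{Spin systems.} The entries of each $\delta_u$ sum to zero, so
\[
 \langle\delta_u,\phi\delta_w\rangle=\langle\delta_u,J_e\delta_w\rangle+\langle\delta_u,(\phi-1-\log\phi)\delta_w\rangle.
\]
Lemma~\ref{lemCoupling} gives $|\log\phi|\le4\beta\le1$. So the entries of $\phi-1-\log\phi$ lie in $[0,12\beta^2]$. After subtracting the constant $6\beta^2$, we see that the last term is at most $6\beta^2\|\delta_u\|_1\|\delta_w\|_1$. Pinsker's inequality gives $g_u\ge\frac12\E\|\delta_u\|_1^2\ge\E\|\delta_u\|_2^2$. Hence
\[
 \sum_{e\subseteq U}D_e\le\tfrac12\E\langle\delta^U,M\delta^U\rangle+6\beta^2\Delta\sum_{u\in U}g_u\le\Big(0.55+\frac38\Big)\sum_{u\in U}g_u+\frac{\|M\|}{2}\E\|\Pi\delta^U\|_2^2.
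\]

\emph{Lower tails.} The event $\{X\le T\}$ is decreasing, so an unpinned vertex has conditional probability at most $p$ of being occupied. Thus for $u\ne v$, either $\delta_u=0$ or $x_u^a(1)\in[0,p]$ for all $a$. The binary entropy has second derivative at most $-1/p$ on $(0,p]$, so $\E\,\delta_u(1)^2\le2pg_u$.

By~\eqref{eqDe}, we need only consider edges with $x_u(1),x_w(1)\in(0,p]$. Let $\zeta=1-e^{-y}$. The optimal coupling satisfies $b_{11}b_{00}=(1-\zeta)b_{10}b_{01}$, so its covariance is $-\zeta b_{10}b_{01}$. Dividing by the product of the two variances gives
\[
 \phi_{11}-\phi_{10}-\phi_{01}+\phi_{00}=-\zeta\phi_{10}\phi_{01}.
\]
The covariance is non-positive, so $1\le\phi_{10},\phi_{01}\le1/(1-p)$. Since $(1-p)^{-2}\le1+4p$, we get
\[
 \langle\delta_u,\phi\delta_w\rangle\le-\zeta\,\delta_u(1)\delta_w(1)+2p\big(\delta_u(1)^2+\delta_w(1)^2\big).
\]
The matrix $M$ acts only on the coordinates of spin $1$. Summing over edges and using $0\le\zeta\le1$,
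\[
 \sum_{e\subseteq U}D_e\le\big(1.1\sqrt\Delta+2p\Delta\big)\sum_{u\in U}2pg_u+\frac\Delta2\,\E\|\Pi\delta^U\|_2^2.
\]
The coefficient of $\sum g_u$ is at most $0.55+0.25$.
\end{proof}

\subsection{Reversing the clamping inequality}

Fix $R\ge1$. Let $\Pi_v$ be the principal submatrix of $\Pi$ indexed by the vertices within distance $R$ of $v$.

\begin{lemma}\label{lemReverse}
If the girth exceeds $2R+2$, then
\[
 H(x_v)+\E B(x^a)\le B(x)+\frac CR+C\,\E\|\Pi\delta\|_2^2+C(\Delta+1)^R\tr\Pi_v.
\]
\end{lemma}

\begin{proof}
Let $\Gamma=\sum_{u\ne v}g_u$. We claim that there is a set $U$, whose complement lies within distance $R$ of $v$, such that
\begin{equation}\label{eqCut}
 \sum_eD_e\le\Gamma+\frac{20\Delta\log q}{R}+C\,\E\|\Pi\delta^U\|_2^2.
\end{equation}
If $\Gamma\ge20\Delta\log q$, take $U=V\setminus\{v\}$. The edges at $v$ contribute at most $\Delta g_v\le\Gamma/20$, and~\eqref{eqConcave} bounds the rest.

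Otherwise, some $j\in\{1,\dots,R\}$ has $\sum_{u\in V_j}g_u\le20\Delta(\log q)/R$. Take $U=V\setminus(V_0\cup\dots\cup V_{j-1})$. The edges not contained in $U$ form a tree, and their endpoints farther from $v$ are the vertices of $V_1\cup\dots\cup V_j$, each occurring once. For such an edge, bound $D_e$ by the value of $g$ at this endpoint. For the other edges use~\eqref{eqConcave}. Only $V_j$ is counted twice, so~\eqref{eqCut} follows.

Finally, $\|\Pi\delta^U\|_2^2\le2\|\Pi\delta\|_2^2+2\|\Pi\delta^{V\setminus U}\|_2^2$, and
\[
 \|\Pi\delta^{V\setminus U}\|_2^2\le\|\delta^{V\setminus U}\|_2^2\,\tr\Pi_v\le2(\Delta+1)^R\tr\Pi_v.
\]
Substituting~\eqref{eqCut} into~\eqref{eqGap} proves the lemma.
\end{proof}

\begin{proof}[Proof of part \textup{(b)} of Theorems~\ref{thmTail} and~\ref{thmSpin}]
By~\eqref{eqRank} we can choose $L=o(n)$ with $\rank\Pi=o(L)$. Let $\nu$ be given by Lemma~\ref{lemPin}, so that
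\begin{equation}\label{eqPinned}
 \log\sum_\sigma W(\sigma)\le H(\nu)+\E_\nu\log W+o(n).
\end{equation}
Let $\Sigma$ be the covariance matrix of the indicators $\1\{\sigma_u=s\}$ under $\nu$. Its Frobenius norm is at most $2n\dep(\nu)$. Therefore
\[
 \tr(\Pi\Sigma)\le2n\dep(\nu)\sqrt{\rank\Pi}=o(n).
\]

Reveal a sample from $\nu$ one vertex at a time, and let $x^{(t)}$ be the conditional marginals after $t$ steps. Apply Lemma~\ref{lemReverse} at each step, take expectations and sum. The entropies add up to $H(\nu)$ by the chain rule. As $x^{(t)}$ is a martingale, the terms $\E\|\Pi\delta\|_2^2$ add up to $\tr(\Pi\Sigma)$. Also $\sum_v\tr\Pi_v\le(\Delta+1)^R\rank\Pi=o(n)$. We obtain
\[
 H(\nu)+\E_\nu\Big[\sum_vh_v(\sigma_v)+\sum_eJ_e(\sigma_e)\Big]\le B(x^{(0)})+\frac{Cn}R+o(n).
\]
For spin systems, this and~\eqref{eqPinned} give $\log Z\le\Phi+Cn/R+o(n)$.

For lower tails, $\nu$ does not depend on $y$, and $\E_\nu X\le T$. Hence
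\[
 \log\P_p(\mathbf X\le T)\le\inf_{y\ge0}\max_b\big\{\cB_p(b)+y(T-X(b))\big\}+\frac{Cn}R+o(n),
\]
where $b$ ranges over the pseudomarginals with vertex marginals $x^{(0)}$. On this compact convex set $\cB_p$ is continuous and concave. By the minimax theorem we may exchange the infimum and the maximum, and the result is at most $\Phi_G(p,T)$. In both cases, let $R\to\infty$ and combine with Section~\ref{secLower}.
\end{proof}

\section{Independent sets in sparse random hypergraphs}\label{secER}

We now prove Theorem~\ref{thmER}. Write $G=G_k(n,d)$ and $p=\lam/(1+\lam)$, so that $Z_G(\lam)=(1+\lam)^n\P_p(\mathbf X=0)$. Fix a fixed point $\pi$.

Let $\T$ be the Galton--Watson hypertree with root $o$ in which each vertex is the top of a Poisson$(d)$ number of edges, each containing $k-1$ new vertices. Let $\T_R$ be its first $R$ generations. Kolmogorov's extension theorem gives variables $(Y_u)_{u\in\T}$ satisfying
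\begin{equation}\label{eqRecursion}
 \frac{Y_u}{1-Y_u}=\lam\prod_{e:\ \mathrm{top}(e)=u}\Big(1-\prod_{w\in e\setminus u}Y_w\Big),
\end{equation}
such that, given $\T_R$, the variables at depth $R$ are independent with law $\pi$. We first show that these variables are determined by the tree. This property is called endogeny in~\cite{AB}.

\begin{lemma}\label{lemEndogeny}
Let $\chi_R(\T)=\E[Y_o\mid\T_R]$ and $\chi=\lim_R\chi_R$. Then $Y_o=\chi(\T)$ almost surely.
\end{lemma}

\begin{proof}
Consider the hard-core model on $\T_R$ with activity $Y_u/(1-Y_u)\le1$ at each vertex $u$ of depth $R$, and activity $\lam$ elsewhere. Let $x_u$ be its occupation probabilities. By~\eqref{eqRecursion}, $x_o=Y_o$. Replacing the value $Y_u$ at a vertex of depth $R$ by $0$ amounts to conditioning on $\sigma_u=0$. This changes the root marginal by $-\cov(\sigma_o,\sigma_u)/(1-x_u)$. Since $x_u\le1/2$, the square of this change is at most the squared correlation of $\sigma_o$ and $\sigma_u$.

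BP is exact on a hypertree, so the marginals of this model satisfy the hypotheses of Lemma~\ref{lemHardCore} with $\zeta=1$. For $R\ge k+1$ the squared correlations therefore sum to at most $2^{-R}$. The Efron--Stein inequality gives $\var(Y_o\mid\T_R)\le2^{-R}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmER}]
\emph{Lower bound.} Lemma~\ref{lemEndogeny} applies at every vertex of $\T$, so $\chi$ satisfies the recursion~\eqref{eqRecursion} almost surely.

Let $\T^e$ consist of one edge $e$ with an independent copy $\T^u$ of $\T$ attached at each $u\in e$. When $\T^e$ is rooted at $u$, its law is that of $\T$ biased by the degree of the root, and so is absolutely continuous with respect to it. Put
\[
 y_u=\chi(\T^u),\qquad x_u=\chi(\T^e\text{ rooted at }u),\qquad t_u=\prod_{w\in e\setminus u}y_w,\qquad N=1-\prod_{u\in e}y_u.
\]
The $y_u$ are independent with law $\pi$. Comparing the recursions for $x_u$ and $y_u$ gives $x_u/(1-x_u)=(1-t_u)y_u/(1-y_u)$. So the $x_u$ are the marginals of the law $b_e$ of independent Bernoulli$(y_u)$ variables conditioned not to be all $1$. Explicitly, $x_u=y_u(1-t_u)/N$ and $1-x_u=(1-y_u)/N$, whence
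\[
 I(b_e)=(k-1)\log N-\sum_{u\in e}x_u\log(1-t_u).
\]
At the root of $\T$, write $Y_o=\lam Q/(1+\lam Q)$. With $H$ now denoting binary entropy, $H(Y_o)+Y_o\log\lam=\log(1+\lam Q)-Y_o\log Q$. The Mecke formula for the Poisson distribution gives $\E[Y_o\log Q]=\frac dk\E\sum_{u\in e}x_u\log(1-t_u)$. Therefore
\begin{equation}\label{eqIdentity}
 \E\big[H(Y_o)+Y_o\log\lam\big]-\frac dk\,\E I(b_e)=\cP(\pi).
\end{equation}

For $z\in[0,1/2]^k$, let $\iota(z)$ be the minimum of $I$ over distributions on $\{0,1\}^k\setminus\{(1,\dots,1)\}$ with marginals $z$. The corresponding maximum entropy is concave and upper semicontinuous on a polytope, and hence continuous. So $\iota$ is continuous.

Give each vertex of $G$ the marginal obtained by applying $\chi_R$ to its $R$-neighborhood, or $0$ if this neighborhood is not a hypertree. Give each edge the coupling that attains $\iota$. This defines $b\in\cL(G)$ with $X(b)=0$. The neighborhoods of the vertices and edges of $G$ converge locally in probability to $\T$ and $\T^e$. Letting $n\to\infty$ and then $R\to\infty$, the quantity $\frac1n\cB_p(b)+\log(1+\lam)$ therefore tends to
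\[
 \E\big[H(Y_o)+Y_o\log\lam\big]-\frac dk\,\E\,\iota\big((x_u)_{u\in e}\big).
\]
By~\eqref{eqIdentity} this is at least $\cP(\pi)$. Theorem~\ref{thmTail} now gives $\frac1n\log Z_G(\lam)\ge\cP(\pi)-o(1)$ whp.

\emph{Upper bound.} This is the interpolation bound of Franz and Leone~\cite{FL} and Panchenko and Talagrand~\cite{PT}. We include the short argument. Occupation probabilities are at most $1/2$, so adding an edge changes $\log Z$ by at most $\log2$. Hence $\log Z$ has variance $O(n)$. At a cost of $o(n)$ in $\E\log Z$, we may also replace the edges by a Poisson$(dn/k)$ number of independent uniform $k$-tuples.

For $t\in[0,1]$, let $Z_t$ be the partition function with Poisson$(tdn/k)$ such tuples and Poisson$((1-t)dn)$ additional factors $1-\sigma_vY_1\cdots Y_{k-1}$. Each additional factor uses an independent uniform vertex $v$ and fresh samples from $\pi$. Then $\frac1n\E\log Z_0=\E\log(1+\lam Q)$. Let $\langle\cdot\rangle$ denote the average over independent Gibbs samples $\sigma^1,\sigma^2,\dots$, and put $O_\ell=\frac1n\sum_v\sigma^1_v\cdots\sigma_v^\ell$ and $m_\ell=\E Y_1^\ell$. Differentiating in the Poisson means and expanding the logarithms gives
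\begin{align*}
 \frac1n\frac{d}{dt}\E\log Z_t&=\frac dk\sum_{\ell\ge1}\frac1\ell\,\E\big\langle kO_\ell m_\ell^{k-1}-O_\ell^k\big\rangle\\
 &\le\frac{d(k-1)}k\sum_{\ell\ge1}\frac{m_\ell^k}\ell=-\frac{d(k-1)}k\,\E\log(1-Y_1\cdots Y_k),
\end{align*}
where we used the convexity of $z\mapsto z^k$ on $[0,\infty)$. Integrating over $t$ gives $\frac1n\E\log Z_1\le\cP(\pi)$, which completes the proof.
\end{proof}

\end{document}
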